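\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Stable irrationality of cubic threefolds with an involution]{Genus $2$ curves on Fano surfaces and stable irrationality of cubic threefolds with an involution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general cubic threefold with an involution, of either of the two types, has no decomposition of the diagonal, and so is not stably rational. For the involutions that produce a genus $2$ curve on the Fano surface, we determine all algebraic curve classes on the very general intermediate Jacobian: they are generated by this curve and its residual genus $4$ curve, and have index $2$ in the Hodge classes. For the other type, the obstruction already appears on a family with three moduli.
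\end{abstract}
\maketitle

\section{Introduction.}

Let $X\subset\PP^4$ be a smooth complex cubic threefold and let $S$ be its Fano surface of lines. By \cite{CG}, the Albanese variety $A=\Alb(S)$ is the intermediate Jacobian of $X$, and $(A,\Theta)$ is not a product of principally polarized abelian varieties. We write
\[
H=H^1(A,\Z)\simeq H^3(X,\Z),\qquad \theta=\Theta^4/4!\in H_2(A,\Z).
\]
The minimal class $\theta$, viewed as an alternating form on $H$, is the intersection form. An incidence divisor of $S$ has class $2\theta$ in $A$. Consider the property:
\begin{itemize}
\item[$(*)$] the class $\theta$ is an integral combination of classes of curves on $A$.
\end{itemize}
Voisin \cite[Theorem 1.7]{Voisin} proved that $(*)$ holds if and only if $X$ has a Chow decomposition of the diagonal. In particular, it holds when $X$ is stably rational.

Special curves on $S$ give new algebraic classes on $A$, and the basic examples come from involutions. Roulleau \cite{R1,R2} attaches an elliptic curve on $S$ to each involution of type I, and a genus $2$ curve to each involution of type II. The corresponding cubics are
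\begin{align*}
\text{type I:}&\quad y^2\ell(x_1,\dots,x_4)+T(x_1,\dots,x_4)=0,\\
\text{type II:}&\quad \textstyle\sum_{i=1}^3x_iq_i(y_1,y_2)+T(x_1,x_2,x_3)=0,
\end{align*}
where $\ell,q_i,T$ have degrees $1,2,3$ and the involution is $y\mapsto-y$. They have $7$ and $6$ moduli. For a general cubic of type II, the incidence divisor of the line $\{x=0\}$ is $D+R$, with $D$ smooth of genus $2$ and $R$ smooth of genus $4$. We decide $(*)$ for the very general member of both families.

\begin{thm}\label{main}
A) Let $X$ be a very general cubic threefold with an involution of type II. The classes of curves on $A$ generate the subgroup
\[
\Z[D]\oplus\Z[R]\subset H_2(A,\Z).
\]
It has index $2$ in the group of Hodge classes and does not contain $\theta$.

B) Property $(*)$ fails for a very general cubic of the form
\begin{equation}\label{cyclic}
w^3+y^2\ell(x_1,x_2,x_3)+T(x_1,x_2,x_3)=0.
\end{equation}
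Hence it fails for a very general cubic threefold with an involution of type I.
\end{thm}

A retract rational variety has a decomposition of the diagonal \cite{CTP}. So does a variety with two unirational parametrizations of coprime degrees, and $X$ has one of degree $2$ \cite{CG}. We obtain:

\begin{cor}
A very general cubic threefold with an involution of type I, or of type II, has no decomposition of the diagonal. It is neither stably rational nor retract rational, and all its unirational parametrizations have even degree.
\end{cor}

Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that $(*)$ fails for a very general cubic threefold. Their criterion uses a degeneration with independent parameters whose vanishing cycles form a non-cographic regular matroid. Such a matroid has at least $9$ elements, whereas our families have $6$, $7$ and $3$ moduli. Either part of Theorem \ref{main} implies their result on cubics by specialization, and part B) gives a short new proof of it. The words ``very general'' cannot be omitted. The stably rational cubic
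\[
(x_4-2x_3)x_1^2+3(x_4+2x_3)x_2^2+3x_3^2x_4-x_4^3+x_5^3=0
\]
of Tschinkel and Zhang \cite{TZ} has the form \eqref{cyclic} and has an involution of type II. The intermediate Jacobians of cubics with an involution were described in \cite{CZ,CMZ}.

Our obstruction is a trilinear form $\Phi:H^3\to\R/\Z$ attached to a cycle of class $\theta$. It is a version of the harmonic volume of B.~Harris \cite{Harris}, and it satisfies $\Phi(u,u,v)=\frac12\theta(u,v)$. We show that a part of $\Phi$ is constant in the family, compute it at the boundary, and find values incompatible with this identity. Combining the rigidity of a normal function with a degeneration is an idea of Green and Voisin \cite{Green}. The use of several vanishing cycles to obstruct the minimal class comes from \cite{EGS}.

Section \ref{sec:cycles} constructs $\Phi$, and Section \ref{sec:I} proves part B). There the rigidity is a first order computation on a ball, of the kind studied in \cite{KK}. Section \ref{sec:II} proves part A). Its main step is the rigidity statement, Proposition \ref{rigid}, for which a first order computation does not suffice. We end with the other configurations of genus $2$ curves found in \cite{R2}, and with a conjecture on the only one that remains undecided.

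\section{One-cycles on abelian varieties.}\label{sec:cycles}

In this section $A$ is any principally polarized abelian variety and $H=H^1(A,\Z)$. We view $u\in H$ as a translation invariant $1$-form. It is the differential of a unique homomorphism $\chi_u:A\to\R/\Z$.

We use the product $*$ of differential characters \cite{CS}. It is bilinear, associative and natural, and it is graded commutative for the degree of the curvature. A character $L$ of degree $2$ is a homomorphism from $1$-cycles to $\R/\Z$ whose value on a boundary $\partial c$ is the integral on $c$ of a $2$-form $\eta$, its curvature. Let $\chi:A\to\R/\Z$ be smooth and let $Z$ be an integral combination of closed oriented surfaces mapping to $A$. If $s$ is a regular value of $\chi$ on $Z$, with level cycle $\gamma_s$, and $\tilde\chi$ is the lift of $\chi$ to $[s,s+1)$, then
\begin{equation}\label{product}
(\chi*L)(Z)=\int_Z\tilde\chi\,\eta\ \pm L(\gamma_s).
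\end{equation}

For an algebraic $1$-cycle $Z$ on $A$, we put
\[
\Phi_Z(u,v,v')=(\chi_u*\chi_v*\chi_{v'})(Z)\in\R/\Z .
\]
This form is trilinear, and it changes sign when two arguments are exchanged. The character $\chi_u*\chi_u$ is flat, with value $\frac12\int_\gamma u$ on a loop $\gamma$. Indeed, on the circle this value is the area of half of the unit square. So \eqref{product} gives
\begin{equation}\label{parity}
\Phi_Z(u,u,v)=\frac12\int_Zu\wedge v\pmod \Z .
\end{equation}

In an algebraic family of principally polarized abelian varieties, the fibers on which $\theta$ is algebraic form a countable union of closed subsets, by properness of relative Chow varieties. Suppose the base is irreducible and equal to this union. Then there is a family $Z$ of cycles of class $\theta$ over a connected finite \'etale Galois cover of a dense open subset. After shrinking, the normalizations of its components form smooth families, so $\Phi_Z$ varies continuously.

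The cycle $Z-(-1)_*Z$ bounds a chain $\Gamma$. The real functional $\nu=\int_\Gamma$ on $H^3(A,\R)=\bigwedge^3H_\R$ satisfies
\[
\nu(u\wedge v\wedge v')=2\Phi_Z(u,v,v')\pmod\Z .
\]
We extend $\nu$ linearly over $\C$. Its restriction to $F^2H^3(A)$ determines it, and is a local lift of the normal function of $Z-(-1)_*Z$. This restriction is holomorphic and satisfies Griffiths transversality \cite[Chapter 7]{VoisinBook}:
\begin{equation}\label{transv}
d(\nu(\xi))=\nu(\nabla\xi)\quad\text{for every holomorphic section $\xi$ of }F^3H^3(A).
\end{equation}

Let us now describe $\Phi_Z$ in a degeneration. Consider period matrices
\[
\tau_n=\begin{pmatrix}\tau'_n&\kappa_n\\ {}^t\kappa_n&\tau''_n\end{pmatrix},
\]
where $\tau'_n$ tends to the period matrix of an abelian variety $A'$, the $\kappa_n$ are bounded, and the eigenvalues of $\operatorname{Im}\tau''_n$ tend to $+\infty$. Write the coordinates on $A_n=\C^g/(\Z^g+\tau_n\Z^g)$ as $w=a+\tau_nb$ with $a,b$ real, and identify the lattices $H$ by means of the basis $da_i,db_i$. With the same block notation, put
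\[
W_0=\langle db''\rangle,\qquad W_1=W_0^\perp=\langle da',db',db''\rangle .
\]
Then $W_1/W_0=H^1(A',\Z)$. The total degree of a cycle $\sum m_iC_i$ is $\sum|m_i|\,\Theta C_i$.

\begin{lem}\label{limit}
Let $Z_n$ be algebraic $1$-cycles on $A_n$ of bounded total degree. Let $e\in W_0$ and $v_j,v'_j\in W_1$. Suppose that every Hodge class in $H_2(A',\Z)$ vanishes on the image of $\eta=\sum v_j\wedge v'_j$. Then $\sum_j\Phi_{Z_n}(e,v_j,v'_j)$ tends to $0$.
\end{lem}

\begin{proof}
It suffices to find, in every subsequence, a further subsequence with limit $0$. Give $A_n$ the flat metric of its polarization. The areas of the $Z_n$ are bounded. Up to a fixed factor, $|dw_i|^2$ and $|db_i|^2$ are the diagonal entries of $\operatorname{Im}\tau_n$ and of its inverse. So the norm of an element of $W_0$ tends to $0$. Since
\begin{equation}\label{dw}
dw'=da'+\tau'_ndb'+\kappa_ndb'',
\end{equation}
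the norm of an element of $W_1$ stays bounded. Therefore
\begin{equation}\label{small}
\int_{Z_n}|u\wedge v|\longrightarrow0\qquad(u\in W_0,\ v\in W_1),
\end{equation}
where multiplicities are taken in absolute value.

Project $A_n$ to the fixed torus $K=\Hom(W_1,\R/\Z)$. The character $L=\sum\chi_{v_j}*\chi_{v'_j}$ comes from $K$. Let $\gamma_{n,s}$ be the image in $K$ of the level cycle $\chi_e=s$ of $Z_n$. By \eqref{small} and the coarea formula, its average length tends to $0$. Along a subsequence, almost every $s$ is good, in the sense that it is a regular value for all $n$ and the length of $\gamma_{n,s}$ tends to $0$. For good $s$, the cycles $\gamma_{n,s}$ bound chains whose areas tend to $0$. In particular $L(\gamma_{n,s})\to0$.

Fix a good $s_0$ and lift $\chi_e$ to $\tilde\chi_e\in[s_0,s_0+1)$. Let $Z_n^s$ be the part of $Z_n$ where $\tilde\chi_e\geq s$, and put $m_n(s)=\int_{Z_n^s}\eta$. For good $s$, we close up the image of $Z_n^s$ with the small chains above, and get a bounded sequence of classes in $H_2(K,\Z)$. Let $c$ be a value taken infinitely often. By \eqref{small}, it vanishes on $W_0\wedge W_1$, so $c\in H_2(A',\Z)$. The forms $dw'_i\wedge dw'_j$ vanish on $Z_n$, so $c$ is a Hodge class by \eqref{dw}. Thus $c(\eta)=0$, and $m_n(s)\to0$. By dominated convergence,
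\[
\int_{Z_n}\tilde\chi_e\,\eta=s_0m_n(s_0)+\int_{s_0}^{s_0+1}m_n(s)\,ds\longrightarrow0 .
\]
We conclude by \eqref{product}.
\end{proof}

\section{Involutions of type I, cyclic cubics.}\label{sec:I}

Let us prove part B) of Theorem \ref{main}. Let $\mathcal R$ be the Jacobian ring of $X$. Recall from \cite{CarlsonGriffiths} that $H^{1,0}(A)\simeq\mathcal R^1$, equivariantly up to the determinant character, and that the codifferential of the period map is the multiplication $\Sym^2\mathcal R^1\to\mathcal R^2\simeq(\mathcal R^3)^\vee$.

Let $X$ be given by \eqref{cyclic} and let $\zeta=e^{2\pi i/3}$. The automorphism $\rho:w\mapsto\zeta w$ acts on $H^{1,0}$ by $\zeta$ on $\langle y,x_1,x_2,x_3\rangle$ and by $\bar\zeta$ on $\langle w\rangle$. As in \cite{ACT}, it makes $H$ a $\Z[\zeta]$-module of rank $5$, and $\theta=\operatorname{Tr}(h/\sqrt{-3})$ for a unimodular hermitian form $h$, linear in the first variable. Up to sign, $y\mapsto-y$ acts on $H$ as the reflection in a primitive vector $u_0$. This reflection is integral, so $h(u_0,u_0)$ divides $2$. Since $A$ is not a product,
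\[
h(u_0,u_0)=\pm2 .
\]
The lattice $H_+=u_0^\perp$ has signature $(3,1)$, up to sign. The $\zeta$-eigenspace of $H_\C$ is $\C u_\zeta\oplus W$, where $u_\zeta$ is the component of $u_0$ and $W\subset H_+\otimes\C$ has dimension $4$. The vector $u_\zeta$ has type $(1,0)$. The space $W^{1,0}$ is the kernel of a linear form $z$, which varies in a ball $\mathbb B\subset\PP(W^\vee)$.

The classes $wx_1,wx_2,wx_3$ are independent in $\mathcal R^2$, so the period map from the cubics \eqref{cyclic} to $\mathbb B$ is a submersion. Suppose that $(*)$ holds for all these cubics. Then $\theta$ is algebraic on all the abelian varieties parametrized by an arithmetic quotient of $\mathbb B$. So there is a family of cycles $Z_0$ of class $\theta$ over a connected finite covering of a dense open subset of $\mathbb B$. We put
\[
Z=Z_0+\rho_*Z_0+\rho^2_*Z_0,\qquad\Phi=\Phi_Z .
\]
The tensor $\sum_k\zeta^k\otimes\zeta^k\otimes\zeta^k\in\Z[\zeta]^{\otimes3}$ has the same product with $\zeta\otimes1\otimes1$, $1\otimes\zeta\otimes1$ and $1\otimes1\otimes\zeta$, as one checks in the complex embeddings. Hence
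\begin{equation}\label{balanced}
\Phi(\zeta u,v,v')=\Phi(u,\zeta v,v')=\Phi(u,v,\zeta v').
\end{equation}

\begin{lem}\label{ball}
For $v,v'\in H$, the function $\Phi(u_0,v,v')$ is constant.
\end{lem}

\begin{proof}
The derivative $d\nu$ is real and $\rho$-invariant. The invariant component of $u_0\wedge v\wedge v'$ lies in the sum of $u_\zeta\wedge\bigwedge^2W$ and its conjugate. So it suffices to show that $\varphi=\nu(u_\zeta\wedge\,\cdot\,)\in\bigwedge^2W^\vee$ is locally constant.

As $u_\zeta\wedge\bigwedge^2W\subset F^2$, the function $\varphi$ is holomorphic. By \eqref{transv}, $d\varphi$ vanishes on $\bigwedge^2\ker z$, that is, $z\wedge d\varphi=0$. Write $z=\epsilon_0+\sum z_j\epsilon_j$ in a basis of $W^\vee$. Then $d\varphi=\sum_j z\wedge\psi_j\,dz_j$ with $\psi_j=\sum_{k=1}^3\psi_{jk}\epsilon_k$. Differentiating $z\wedge d\varphi=0$ gives $\epsilon_i\wedge\psi_j=\epsilon_j\wedge\psi_i$. Thus $\psi_{jk}=0$ and $\psi_{jj}=-\psi_{kk}$ for $j\neq k$. There are three indices, so all $\psi_j$ vanish.
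\end{proof}

Let $e\in H_+$ be nonzero with $h(e,e)=0$. Along a geodesic of $\mathbb B$ tending to the cusp of $e$, the period matrices have the shape required in Lemma \ref{limit}, with $W_0=\Q(\zeta)e\cap H$. We may move such a sequence slightly so that $Z$ is defined on it. The form $h$ is definite on $W_1/W_0$, so $\rho$ acts by a scalar on $H^{1,0}(A')$ and fixes the Hodge classes of $H_2(A',\Z)$. For $v\in W_1$, we can therefore apply Lemma \ref{limit} to $\eta=\zeta u_0\wedge\zeta v-u_0\wedge v$. With \eqref{balanced} and Lemma \ref{ball}, it gives $\Phi(e,u_0,(\zeta^2-1)v)=0$.

From now on we tensor the lattices with $\Z_{(2)}$. The ring $\mathcal O=\Z_{(2)}[\zeta]$ is a discrete valuation ring with uniformizer $2$. The element $\zeta^2-1$ is a unit in it, and its trace is surjective. The form
\[
b(v,v')=\Phi(u_0,v,v')\in\R/\Z_{(2)}
\]
is skew-symmetric, satisfies $b(\lambda v,v')=b(v,\lambda v')$ for $\lambda\in\mathcal O$, and
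\begin{equation}\label{cusp}
b(e,v)=0\quad\text{if } e\in H_+\text{ and } h(e,e)=h(v,e)=0 .
\end{equation}

\begin{lem}
We have $b(H_+,H)=0$.
\end{lem}

\begin{proof}
By Meyer's theorem, $H_+$ contains a primitive isotropic vector $e$. It is independent of $u_0$ modulo $2$. Indeed, if $e-\lambda u_0=2v$, then $\pm2\lambda\bar\lambda=4h(v,v)$, so $2$ divides $\lambda$ and hence $e$. By unimodularity there is $e'\in H_+$ with $h(e',e)=1$. After adding a multiple of $e$, we may suppose $e'$ isotropic. The lattice $\Lambda=\langle e,e'\rangle^\perp\subset H$ is unimodular, and $b(e,\Lambda)=b(e',\Lambda)=0$ by \eqref{cusp}.

Let $v\in\Lambda\cap H_+$ and $v'\in\Lambda$. Choose $c\in\mathcal O$ with $c+\bar c=-h(v,v)$. The vector $e+v+ce'$ is isotropic and orthogonal to $v'-h(v',v)e'$. So \eqref{cusp} gives
\[
b(v,v')=b(e,h(v',v)e').
\]
The equality $b(\zeta v,v')=b(v,\zeta v')$ now reads $b(e,(\zeta-\bar\zeta)h(v',v)e')=0$. As $h(v',v)$ takes all values in $\mathcal O$, we get $b(e,\mathcal Oe')=0$, and then $b(v,v')=0$.
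\end{proof}

Choose $u$ with $h(u,u_0)=1$. Then $H=H_+\oplus\mathcal Ou$ and $u_0\in H_++2\mathcal Ou$. On $\mathcal Ou$ the form $b$ is both symmetric and skew-symmetric, so $2b=0$. Thus $b(u_0,H)=0$. But \eqref{parity} gives $b(u_0,v)=\frac32\theta(u_0,v)$, which is nonzero for some $v$ because $u_0$ is primitive. This contradiction proves the first assertion of B). The second follows by specialization.

\section{Involutions of type II, genus $2$ curves and the minimal class.}\label{sec:II}

\subsection{The family and its normal functions.}

A general cubic with an involution $\sigma$ of type II is
\[
X_T=\{x_1y_1^2+2x_2y_1y_2+x_3y_2^2+T(x_1,x_2,x_3)=0\}.
\]
Put $Q=x_1x_3-x_2^2$. Let $\cP$ be the space of cubic forms $T$ with six distinct zeros on the conic $Q=0$, and let $\Delta\subset\cP$ be the irreducible divisor of singular plane cubics. For $T\in\cP$, the singular points of $X_T$ are those of the curve $T=0$ in the plane $y=0$. A node of this curve is a node of $X_T$.

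The curves $D$ and $R$ are double covers of $Q=0$ and of $T=0$, branched at the six common points; the second is given by $\sqrt Q$. Let $H_\pm\subset H$ be the eigenlattices of $\sigma$. Over $\Q$, the Hodge structure $H_-$ is $H^1(D)$, and $H_+$ is the anti-invariant part of $H^1(R)$. The curves $D$ and $R$ map to translates of the two corresponding abelian subvarieties of $A$. For these facts, see \cite[\S2]{CMZ}.

Let $\bigwedge^2_0H_+\subset\bigwedge^2H_+$ be the kernel of $\theta$, and put
\[
V=\Big(H_-\otimes\textstyle\bigwedge^2_0H_+\Big)\otimes\Q\ \subset\ \bigwedge^3H_\Q .
\]

\begin{prop}\label{rigid}
Let $Z$ be a family of $1$-cycles on $A$ over a connected finite \'etale cover of a dense open subset of $\cP\setminus\Delta$. Then $\nu|_V$ is rational. In particular, $\Phi_Z(u,v,v')$ is locally constant whenever $u\wedge v\wedge v'\in V$.
\end{prop}

The proof takes the next three paragraphs. In them, $\nu$ denotes the restriction to $F^2V$, and we may assume that the cover is Galois.

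Choose locally flat symplectic bases $\alpha_i,\beta_i$ of $H_+\otimes\Q$ and $\alpha'_a,\beta'_a$ of $H_-\otimes\Q$. The normalized holomorphic forms are
\[
\omega_i=\alpha_i+\sum_k\tau_{ik}\beta_k\quad(1\leq i\leq3),\qquad \eta=\alpha'+\Omega\beta',
\]
where $\eta,\alpha',\beta'$ are columns of length $2$. The functional $\nu$ is given by the following vectors of $\C^2$:
\[
f_{ij}=\nu(\eta\wedge\omega_i\wedge\omega_j),\quad
\mu_{ij}=\nu(\beta'\wedge\omega_i\wedge\omega_j),\quad
M_{ij}=\nu(\eta\wedge\beta_i\wedge\omega_j).
\]
Since we work on $\bigwedge^2_0$, the $M_{ii}$ are defined only up to adding the same vector to all three. We write $M=0$ when $M$ is scalar. Equation \eqref{transv} becomes
\begin{equation}\label{system}
df_{ij}=d\Omega\,\mu_{ij}+\sum_k\big(M_{kj}\,d\tau_{ik}-M_{ki}\,d\tau_{jk}\big).
\end{equation}
Every flat functional on $V_\C$ gives a solution of this linear system.

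\subsection{Ramification outside the discriminant.}

\begin{lem}\label{symbol}
The following holds at every point of $\cP\setminus\Delta$ outside a closed subset of codimension at least $2$. Suppose that vectors $\mu_{ij},M_{ij},\kappa_{ij}\in\C^2$ and a covector $\xi$ satisfy
\begin{equation}\label{char}
d\Omega\,\mu_{ij}+\sum_k\big(M_{kj}\,d\tau_{ik}-M_{ki}\,d\tau_{jk}\big)=\kappa_{ij}\,\xi
\end{equation}
for all $i\neq j$. Then $\mu=0$ and $M=0$.
\end{lem}

\begin{proof}
In the Jacobian ring we have $y_1^2=-\partial_1T$, $2y_1y_2=-\partial_2T$ and $y_2^2=-\partial_3T$. So the tangent space of $\cP$ maps onto $(\mathcal R^3)^\sigma$, and its dual $(\mathcal R^2)^\sigma$ is the space of quadratic forms in $x$. In suitable coordinates $x_i$, the codifferential of the period map identifies $d\tau_{ij}$ with $x_ix_j$. It identifies $d\Omega$ with a symmetric matrix $P(x)$ whose entries form a basis of the net $\mathcal N$ of polar conics of $T$. This net has no base point, so it defines a finite map $\phi:\PP^2\to\PP^2$. The quartic $\det P=0$ is the preimage under $\phi$ of the dual conic $Q^\vee$.

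If $\xi$ is not a nonzero element of $(\mathcal R^2)^\sigma$, both sides of \eqref{char} vanish. So we may assume that $\xi$ is a nonzero quadratic form. Multiply \eqref{char} by $x_k$ and sum over the cyclic permutations $(i,j,k)$ of $(1,2,3)$. The terms in $M$ cancel, and we get
\[
P(x)\mu(x)=\xi(x)\kappa(x),\qquad \mu(x)=x_1\mu_{23}+x_2\mu_{31}+x_3\mu_{12},
\]
with $\kappa(x)$ defined in the same way. If $\mu=0$, then $\kappa=0$, and \eqref{char} says that $M$ is scalar.

Suppose $\mu\neq0$. Multiplying by the adjugate of $P$ shows that $\xi$ divides $(\det P)\mu(x)$, so $\xi$ and $\det P$ have a common factor. We fix $T$ and show that the conics $Q$ for which this occurs have codimension at least $2$. As all smooth conics are projectively equivalent, this will prove the lemma.

If $\det P$ vanishes on a line, then $Q^\vee$ is the image of that line, so it varies in dimension at most $2$. Otherwise $\xi=0$ is a smooth conic $C$ with $\phi(C)=Q^\vee$. Let $m_1,m_2$ be the components of $\mu(x)$. On $C$, the equation $P\mu=0$ gives
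\[
P=c\begin{pmatrix}m_2^2&-m_1m_2\\-m_1m_2&m_1^2\end{pmatrix}
\]
for a rational function $c$. Since $P$ vanishes nowhere, $c$ has no zero and is constant, and $m_1,m_2$ are independent. Thus $\mathcal N$ lies in the $4$-dimensional space $\langle\xi,m_1^2,m_1m_2,m_2^2\rangle$. It therefore contains a pencil of conics singular at the point $p=\{m_1=m_2=0\}$, so $d\phi_p=0$. There are finitely many such points, because $\phi$ is finite. Given $p$, the $4$-dimensional space is determined, as the sum of $\mathcal N$ and of the conics singular at $p$. So $C$ and $Q^\vee$ vary in dimension at most $3$.
\end{proof}

\begin{cor}\label{etale}
The normal function $\nu$ is defined and holomorphic on a finite \'etale cover of $\cP\setminus\Delta$.
\end{cor}

\begin{proof}
Let $q=0$ be a local equation of a divisor of $\cP\setminus\Delta$ at a general point. The cycles specialize there, so each branch of $\nu$ is holomorphic in a root $q^{1/d}$. The terms with non-integral exponent form a solution $(f,\mu,M)$ of \eqref{system}. Suppose $(\mu,M)\neq0$, and let $n$ be its order in $q$. Then $\partial f/\partial q=O(q^n)$, so $f=O(q^{n+1})$. The coefficient of $q^n$ in \eqref{system} is a relation \eqref{char} with $\xi=dq$, contrary to Lemma \ref{symbol}. So $(\mu,M)=0$, and then $f=0$. Thus the branches of $\nu$ are unramified in codimension $1$. We conclude by purity of the branch locus and Hartogs' theorem.
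\end{proof}

\subsection{Degeneration to a triangle.}

Call $T_0\in\cP$ a triangle if it is a product of three independent linear forms. The affine space
\[
\mathbb A=\{T_0+Q\ell:\ \ell\text{ linear}\}\subset\cP
\]
smooths its three nodes independently. Near $T_0$ we have $\Delta=\{q_1q_2q_3=0\}$, with normal crossings. The vanishing cycles of the three nodes span a Lagrangian subspace of $H_+\otimes\Q$, and we take them as $\beta_1,\beta_2,\beta_3$. By the Picard--Lefschetz formula we can take $q_k=\exp(2\pi i\tau_{kk})$. The matrix $\Omega$ and the functions
\[
z_1=\tau_{23},\qquad z_2=\tau_{13},\qquad z_3=\tau_{12}
\]
are holomorphic at $T_0$.

\begin{lem}\label{periods}
Near a general point of the stratum $q_1=q_2=q_3=0$, the functions $z_k$ are independent, and $\Omega$ is a locally invertible function of them. Put $\Omega_j=\partial\Omega/\partial z_j$ and $\Omega_{jk}=\partial^2\Omega/\partial z_j\partial z_k$. For a suitable basis of $H_-\otimes\Q$ and every $\lambda\in\C$, the matrices $\Omega_j$ and
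\[
K_\lambda=\lambda\Omega_1-2\Omega_{23}+\Omega_2\Omega_3^{-1}\Omega_{33}+\Omega_3\Omega_2^{-1}\Omega_{22}
\]
are generically invertible on the stratum.
\end{lem}

\begin{proof}
The variety of triangles with ordered sides is irreducible. By analytic continuation, it suffices to check the assertions in one region. We may multiply $\Omega$ and the $z_k$ by nonzero constants, which only changes $\lambda$, and we may add constants to them.

Take coordinates in which
\[
T_0=x_1x_2x_3,\qquad Q=x_1x_2+x_1x_3+x_2x_3+t_1x_1^2+t_2x_2^2+t_3x_3^2 .
\]
The periods depend only on $t_1,t_2,t_3$. On the nodal curve $R$, the form $\omega_1$ has poles only above $(1:0:0)$ and vanishes above the side $x_1=0$. Above the side $x_3=0$, with $x_2=1$, it is a constant multiple of $\sqrt{t_1}\,dx_1/\sqrt{t_1x_1^2+x_1+t_2}$. We get $z_3$ by integrating between the two points above $x_1=0$. Hence, after normalizing,
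\[
z_k=\tfrac12\operatorname{artanh}\big(2\sqrt{t_it_j}\big),\qquad\{i,j,k\}=\{1,2,3\}.
\]

Put $t_1=1-r^2$ and let $t_2,t_3$ tend to $0$. In the limit, $u=(x_1+x_2)/x_1$ is a coordinate on the conic. The branch points of $D$ are then $1$, $r^2$, and two double points at $0$ and $\infty$. To first order, the double points split into pairs at distance $r^2t_3$ in the coordinate $u$, and $t_2$ in the coordinate $1/u$. The degeneration formulas for periods \cite[Chapter III]{Fay} give, in a suitable basis,
\[
\pi i\,\Omega=\begin{pmatrix}\log(t_1t_2)&\log\frac{1+r}{1-r}\\[2pt] \log\frac{1+r}{1-r}&\log(t_1t_3)\end{pmatrix},
\]
up to a constant and to a holomorphic term that vanishes for $t_2=t_3=0$. Here $t_1t_2$ and $t_1t_3$ are the leading terms of the cross-ratios of the two pairs with $1,r^2$. The other entry comes from the cross-ratio of the preimages $\pm1,\pm r$ of the two nodes, in the coordinate $\sqrt{(u-r^2)/(u-1)}$ on the normalization.

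So we can compute with the model
\[
z_k=\sqrt{t_it_j},\qquad\Omega=\begin{pmatrix}\log z_3&s\\ s&\log z_2\end{pmatrix},\qquad r=\tanh s,\qquad\frac{z_2z_3}{z_1}=1-r^2 .
\]
The errors in $\log z_k$ and in $\Omega$, together with all their logarithmic derivatives, tend to $0$. In the model, the $z_k$ are independent and so are the three entries of $\Omega$. The first two derivatives of $s$ with respect to $\log(z_1/z_2z_3)$ are
\[
p=\frac1{2r},\qquad p'=-\frac{1-r^2}{4r^3}.
\]
Put $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $B_k=z_k\Omega_k$. Then
\[
B_1=pJ,\qquad B_2=\begin{pmatrix}0&-p\\-p&1\end{pmatrix},\qquad B_3=\begin{pmatrix}1&-p\\-p&0\end{pmatrix},
\]
all of determinant $-p^2$. Moreover $z_2z_3\Omega_{23}=p'J$, $z_k^2\Omega_{kk}=p'J-B_k$ for $k=2,3$, and $B_2B_3^{-1}+B_3B_2^{-1}=(2-p^{-2})I$. Therefore
\[
z_2z_3K_\lambda=\frac{(1+\lambda/2)(1-r^2)+1}{r}\,J-I .
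\]
The coefficient of $J$ is an odd function of $r$, so it is not identically $\pm1$, and the determinant is not identically zero.
\end{proof}

\begin{lem}\label{exponents}
Consider a solution of \eqref{system} that is holomorphic near a triangle in the roots $q_k^{1/d}$ and the other coordinates. If it vanishes for $q_1=q_2=q_3=0$, then it is zero.
\end{lem}

\begin{proof}
Suppose not. Expand it in monomials $q_1^{n_1}q_2^{n_2}q_3^{n_3}$ and take an exponent $n\neq0$ that occurs and is minimal for the componentwise order. These minimal exponents do not depend on the basis of $H_-\otimes\Q$. So we may assume that $n_1\neq0$ and use the basis of Lemma \ref{periods}. Put $\lambda_k=2\pi in_k$ and $\lambda=\lambda_1$. We now write $(f,\mu,M)$ for the coefficient of $q^n$. We restrict it to a general $3$-dimensional slice of the stratum, with coordinates $z_1,z_2,z_3$.

The coefficients of the $d\tau_{kk}$ in \eqref{system} give
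\begin{equation}\label{residue}
M_{ij}=\lambda_if_{ij},\qquad\lambda_kf_{ij}=0,\qquad\{i,j,k\}=\{1,2,3\}.
\end{equation}
So $f_{23}=M_{23}=M_{32}=0$. Put $m=\mu_{23}$. The coefficients of the $dz_k$ in the equation for $f_{23}$ give
\begin{equation}\label{first}
M_{33}-M_{22}=-\Omega_1m,\qquad\lambda f_{12}=\Omega_2m,\qquad\lambda f_{13}=-\Omega_3m .
\end{equation}

We claim that $m=0$. If $\lambda_2$ or $\lambda_3$ is nonzero, this follows from \eqref{residue} and \eqref{first}. Otherwise $M_{21}=M_{31}=0$, and the two remaining equations are
\begin{align*}
df_{12}&=d\Omega\,\mu_{12}+(M_{22}-M_{11})\,dz_3,\\
df_{13}&=d\Omega\,\mu_{13}+(M_{33}-M_{11})\,dz_2 .
\end{align*}
With $\partial_k=\partial/\partial z_k$, they give $\mu_{12}=\Omega_2^{-1}\partial_2f_{12}$ and $\mu_{13}=\Omega_3^{-1}\partial_3f_{13}$. Using \eqref{first}, we obtain
\begin{align*}
\lambda(M_{22}-M_{11})&=\Omega_2\partial_3m-\Omega_3\partial_2m+(\Omega_{23}-\Omega_3\Omega_2^{-1}\Omega_{22})m,\\
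\lambda(M_{33}-M_{11})&=\Omega_2\partial_3m-\Omega_3\partial_2m-(\Omega_{23}-\Omega_2\Omega_3^{-1}\Omega_{33})m .
\end{align*}
The derivatives of $m$ cancel in the difference. Comparing with \eqref{first} gives $K_\lambda m=0$, so $m=0$ by Lemma \ref{periods}.

Thus $f=0$, and $M$ is diagonal by \eqref{residue}. The system reduces to $d\Omega\,\mu_{ij}=(M_{ii}-M_{jj})\,dz_k$. The coefficient of $dz_i$ gives $\mu_{ij}=0$, and then $M=0$. So the coefficient of $q^n$ is zero, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}.}

Normal functions of algebraic cycles are admissible \cite{Saito,SaitoNF}. We use two consequences at a general point of a boundary divisor with unipotent monodromy. First, after adding a rational flat functional, a lift $\nu$ becomes invariant under the local monodromy, and it then extends holomorphically on the canonical extension of $F^2V$. Second, the local invariants of an admissible variation of mixed Hodge structure form an admissible variation on a dense open subset of the divisor. Fix a general triangle $T_0$.

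\smallskip
\emph{a) Modulo rational functionals, $\nu$ is single valued on $\mathbb A\setminus\Delta$.} By Corollary \ref{etale}, each branch of the normal function near $T_0$ is defined on a cover given by roots $q_k^{1/d}$. It has a class in $H^1(\Z^3,V^\vee)$, whose restriction to each factor $\Z$ is zero by admissibility. We have $H_+\otimes\Q=\bigoplus\langle\alpha_k,\beta_k\rangle$, so $V^\vee$ is a sum of external tensor products of representations of the three factors. By the K\"unneth formula, the class is zero.

After adding a rational functional, $\nu$ is therefore holomorphic in the $q_k^{1/d}$. Its terms with non-integral exponent form a solution of \eqref{system}, which is zero by Lemma \ref{exponents}. So $\nu$ is holomorphic at $T_0$. As $\Delta$ is irreducible, the branches of $\nu$ modulo rational functionals are unramified along $\Delta$. By purity they form a finite \'etale cover of $\cP$, which is trivial over $\mathbb A\simeq\C^3$.

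\smallskip
\emph{b) At $T_0$, the vectors $M_{ii}-M_{jj}$ lie in $\Q^2+\Omega\Q^2$.} On $\mathbb A$, the curve $D$ and the Hodge structure $H_-$ are constant. For each point $p$ outside the conic, exactly one member of $\mathbb A$ is singular at $p$. So $\Delta\cap\mathbb A$ is an irreducible surface. It is birational to $\PP^2$, since it contains cubics with a single node near $T_0$.

By a), $\nu$ defines an admissible extension of $\Q$ by $V^\vee(-1)$ on an open subset of $\mathbb A$. We take local invariants along $\Delta\cap\mathbb A$. On a dense open subset $Y$ of this surface, we get an admissible extension of $\Q$ by $(V/NV)^\vee(-1)$, where $N$ is the logarithm of the monodromy. Let $e$ be the vanishing cycle and let $e'\in H_+\otimes\Q$ satisfy $\theta(e',e)=1$. Modulo the image of $N$, the projection of $e\wedge e'$ to $\bigwedge^2_0H_+\otimes\Q$ is independent of the choices, and is a Hodge class. So it defines a morphism $(H_-\otimes\Q)(-1)\to V/NV$.

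Pushing out by its dual, we obtain an admissible extension on $Y$ of $\Q$ by the constant Hodge structure $H_-^\vee\otimes\Q$. Since $Y$ is rational, $H^1(Y)$ is pure of weight $2$. So $H^1(Y)\otimes H_-^\vee$ has weight $1$ and contains no nonzero Hodge class. The extension therefore has trivial monodromy, and it is constant by the theorem of the fixed part.

On the branch $q_k=0$, the Hodge class above is the projection of $\beta_k\wedge\omega_k$. So the class of the extension is
\[
M_{kk}-\tfrac13(M_{11}+M_{22}+M_{33})\ \in\ \C^2/(\Q^2+\Omega\Q^2).
\]
This class is the same on dense open subsets of the three branches. A holomorphic function with countably many values is locally constant, so the equality persists at $T_0$. This proves b).

\smallskip
\emph{c) The functional $\nu$ is flat.} Let $T_0$ vary. By b) and countability, on an open subset of the stratum we can write $M_{kk}=a_k+\Omega b_k$ with constant vectors $a_k,b_k$. Subtract from $\nu$ the flat functional in $\bigoplus_kH_{-,\C}^\vee\otimes(\beta_k^\vee\wedge\alpha_k^\vee)$ that has these values. It is invariant under the local monodromy, so the difference is still holomorphic in the $q_k$. On the stratum, \eqref{residue} with $\lambda_k=0$ shows that now $M=0$. Hence $df_{ij}=d\Omega\,\mu_{ij}$ there, and $d\Omega\wedge d\mu_{ij}=0$.

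Write $d\Omega=\left(\begin{smallmatrix}\xi_1&\xi_2\\ \xi_2&\xi_3\end{smallmatrix}\right)$; the $\xi_k$ are independent by Lemma \ref{periods}. By Cartan's lemma, both components of $d\mu_{ij}$ lie in $\langle\xi_1,\xi_2\rangle\cap\langle\xi_2,\xi_3\rangle=\langle\xi_2\rangle$. The two equations then force them to vanish. Thus $\mu_{ij}$ and $f_{ij}-\Omega\mu_{ij}$ are constant on the stratum. These are the values of an invariant flat functional in $\bigoplus H_{-,\C}^\vee\otimes(\alpha_i^\vee\wedge\alpha_j^\vee)$. After subtracting it too, we get zero by Lemma \ref{exponents}. So $\nu$ is the restriction to $F^2V$ of a flat functional $v\in V_\C^\vee$.

\smallskip
\emph{d) The functional $v$ is rational.} Let $G$ be the monodromy group of $\mathbb A\setminus\Delta$. It is generated by the transvections in the vanishing cycles, which form one orbit up to sign. By semisimplicity of monodromy, their span is nondegenerate. It contains the $\beta_k$, so it is $H_+\otimes\Q$. Hence $G$ is Zariski dense in $\operatorname{Sp}(H_+)$, by the theorem of Kazhdan and Margulis \cite[5.10--5.11]{Deligne}, and it acts trivially on $H_-$.

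The flat functionals that vanish on $F^2V$ along $\mathbb A\setminus\Delta$ form a $G$-submodule. It is of the form $U\otimes(\bigwedge_0^2H_+)^\vee$ with $U\subset H_{-,\C}^\vee$. Since $F^2V$ contains $H_-\otimes\bigwedge^2H_+^{1,0}$, we have $U=0$. By a), it follows that $gv-v$ is rational for all $g\in G$. As $V^\vee$ has no $G$-invariants, $v$ is rational. A real functional on $V$ is determined by its restriction to $F^2V$, so Proposition \ref{rigid} follows by analytic continuation. \qed

\subsection{Vanishing cycles, end of the proof of Theorem \ref{main}.}

Suppose that $\theta$ is algebraic for all $T\in\cP\setminus\Delta$. Choose a family $Z$ of cycles of class $\theta$, and let $\Phi=\Phi_Z$ at a base point. For $u\in H$ and $v\in H_+$, put
\[
u^\pm=u\pm\sigma u,\qquad\Psi(u,v)=\Phi(u^-,u,v).
\]
Call $e\in H_+$ nodal if it is the vanishing cycle of a path ending at a smooth point of $\Delta$.

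\begin{lem}\label{vanish}
If $e$ is nodal and $\theta(u,e)=0$, then $\Psi(u,e)=0$.
\end{lem}

\begin{proof}
We have $u^-\wedge u\wedge e=\frac12u^-\wedge u^+\wedge e\in V$. By Proposition \ref{rigid}, $\Psi(u,e)$ is constant along the path. We may assume that $Z$ is defined along the path and that it ends at a very general point of $\Delta$. There, the abelian part $A'$ is isogenous to $J(D)\times A'_+$, where $A'_+$ comes from $H_+$. Along $\Delta\cap\mathbb A$, the factor $J(D)$ is constant. The factor $A'_+$ degenerates totally at a triangle, so it has no constant factor. Thus $\Hom(J(D),A'_+)=0$, and the Hodge classes of $A'$ vanish on $u^-\wedge u=\frac12u^-\wedge u^+$. We conclude by Lemma \ref{limit}.
\end{proof}

\begin{lem}\label{E6}
There exist $a_1,a_2\in H$ and a set $\mathcal E$ of nodal classes such that:

a) $\theta(a_1,a_2)=\pm1$ and $\theta(a_i,\sigma a_j)=0$ for all $i,j$;

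b) the lattice generated by $\mathcal E$ contains $a_1^+$ and $a_2^+$;

c) the graph on $\mathcal E$ whose edges are the pairs with $\theta(e,e')=\pm1$ is connected and has an edge.
\end{lem}

\begin{proof}
We use an $E_6$ singularity. Consider the $\sigma$-invariant cubic forms
\[
x_1y_1^2+x_3y_2^2+x_1^2x_3+x_2^3+x_3^2(c_1x_1+c_2x_2+c_3x_3),
\]
with $c_1,c_2$ general and $c_3$ variable. For $x_3=1$ and $x'_1=x_1+(y_1^2+c_1)/2$, they become
\[
x_1'^2+y_2^2-\tfrac14(y_1^2+c_1)^2+(x_2^3+c_2x_2)+c_3 .
\]
The quartic in $y_1$ has vanishing cycles $\delta_-,\delta_0,\delta_+$ forming an $A_3$ chain. The cycles $\delta_\pm$ vanish simultaneously and are exchanged by $\sigma$, up to sign. The cubic in $x_2$ has vanishing cycles $\epsilon_1,\epsilon_2$ forming an $A_2$ chain. By \cite{Gabrielov}, the tensor products are vanishing cycles of the sum. The intersection formulas given there show that $e_j=\delta_0\otimes\epsilon_j$ and $a_j=\delta_+\otimes\epsilon_j$ satisfy a), and that
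\[
\theta(e_1,e_2)=\pm1,\qquad\theta(e_j,a_j)=\pm1,\qquad|\theta(e_i,a_j)|\leq1 .
\]

These cycles and their monodromy are supported in a bounded region of the chart. So they persist when we move the paths slightly in the space of all $\sigma$-invariant cubic forms. After such a move, the paths consist of smooth cubics projectively equivalent to cubics $X_T$, apart from their end points. The cycle $e_j$ vanishes at a node in the plane $y=0$, so it is nodal.

The monodromy around the pair of nodes of $a_j$ and $\sigma a_j$, and its inverse, send $e_j$ to $e_j\pm a_j^+$. So both of these classes are nodal. For $i\neq j$ we have $\theta(e_i,a_j^+)\in\{0,\pm2\}$. Hence one of the two, say $e'_j$, satisfies $\theta(e_i,e'_j)=\pm1$. We take $\mathcal E=\{\pm e_1,\pm e_2,\pm e'_1,\pm e'_2\}$.
\end{proof}

Let $e,e'\in\mathcal E$ satisfy $\theta(e',e)=1$. We apply Lemma \ref{vanish} to $u-\theta(u,e)e'$, which has the same anti-invariant part as $u$. It gives
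\[
\Psi(u,e)=\theta(u,e)\,l_e(u),\qquad l_e(u)=\Phi(u^-,e',e).
\]
The additive function $l_e$ does not depend on $e'$, because we can arrange $\theta(u,e)=1$ without changing $u^-$. Also $l_{e'}(u)=\Phi(u^-,-e,e')=l_e(u)$. By Lemma \ref{E6}, all the $l_e$ are therefore equal to one function $l$, and
\begin{equation}\label{linear}
\Psi(u,a_j^+)=\theta(u,a_j^+)\,l(u)\qquad(u\in H,\ j=1,2).
\end{equation}

Let us compute in two ways the element
\[
\Sigma=\Psi(a_1+a_2,a_1^+)-\Psi(a_1,a_1^+)-\Psi(a_2,a_1^+)+\Psi(a_1,a_2^+)\in\R/\Z .
\]
We have $\theta(a_1,a_1^+)=0$ and $\theta(a_2,a_1^+)=-\theta(a_1,a_2^+)=\pm1$. So \eqref{linear} gives
\[
\Sigma=\pm\big(l(a_1+a_2)-l(a_2)-l(a_1)\big)=0 .
\]
On the other hand, by trilinearity,
\[
\Sigma=\Phi(a_1^-,a_2,a_1^+)+\Phi(a_2^-,a_1,a_1^+)+\Phi(a_1^-,a_1,a_2^+).
\]
Substitute $a_j^-=2a_j-a_j^+$. The term $2\Phi(a_1,a_1,a_2^+)$ is zero, and four other terms cancel in pairs by skew-symmetry. By \eqref{parity}, what remains is
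\[
\Sigma=\Phi(a_1^+,a_1^+,a_2)=\tfrac12\theta(a_1^+,a_2)=\tfrac12 .
\]
This contradiction shows that $\theta$ is not algebraic for very general $T$.

It remains to identify the algebraic classes. We saw in the proof of Lemma \ref{symbol} that $\tau$ and $\Omega$ are both submersions to Siegel spaces. So for very general $T$, the rational endomorphism algebra of $A$ is $\Q[\sigma]$. Since $A$ is not a product, its endomorphism ring is $\Z[\sigma]$. The Hodge classes in $H_2(A,\Z)$ are thus the forms $\theta(\,\cdot\,,\varphi\,\cdot\,)$ with $\varphi\in\Z[\sigma]$. We have $[D]+[R]=2\theta$, and the two curves lie in translates of the two complementary abelian subvarieties. So $[D]$ and $[R]$ correspond to $1-\sigma$ and $1+\sigma$. They generate a subgroup of index $2$, and the other coset contains the non-algebraic class $\theta$. This proves part A). \qed

\subsection{The other configurations of genus $2$ curves.}

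Roulleau \cite{R2} studies cubics of type $G$, for seven groups $G$ generated by involutions of type II. An element of order $3$ or $5$ of such a group has trace $-1$ or $0$, respectively, on $H^{1,0}(A)$. The larger groups behave in the opposite way to $\Z/2\Z$. This is an easy consequence of the theorem of Beckmann and de Gaay Fortman \cite{BG}: the integral Hodge conjecture for $1$-cycles holds on products of Jacobians.

\begin{prop}\label{dihedral}
Every smooth cubic threefold of dihedral type $\mathbb D_3$ or $\mathbb D_5$ satisfies $(*)$.
\end{prop}

\begin{proof}
Let $\rho$ be a nontrivial rotation and $\sigma$ a reflection. The lattice $H^\rho$ has rank $2$, its orthogonal complement $H'$ has rank $8$, and their sum has odd index in $H$. The lattice $L=(H')^\sigma$ has rank $4$. For $v\in H'$ we have
\[
(1-\rho^2)\sigma v=(1+\sigma)v-\rho(1+\sigma)\rho^{-1}v\in L+\rho L .
\]
So $L\oplus\rho L$ has odd index in $H'$. The ring $\Z_2[\rho]/(\sum\rho^k)$ is an unramified quadratic extension of its $\sigma$-invariants, so $H'\otimes\Z_2$ is free over $\Z_2[\sigma]$. Hence $L\otimes\Z_2=(1+\sigma)H'\otimes\Z_2$, and $\theta/2$ is unimodular on it. The abelian surface defined by $L$ therefore has an isogeny of odd degree to a principally polarized surface.

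It follows that there is an isogeny of odd degree from a product of Jacobians onto $A$. By \cite{BG}, an odd multiple of $\theta$ is algebraic. So is $2\theta$, and hence $\theta$.
\end{proof}

The groups $\mathbb D_6$, $\mathbb A_5$ and $PSL_2(\mathbb F_{11})$ contain $\mathbb D_3$. For a very general cubic of each type, we thus have:
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
Group $G$ & $\Z/2\Z$ & $\mathbb D_2$ & $\mathbb D_3$ & $\mathbb D_5$ & $\mathbb D_6$ & $\mathbb A_5$ & $PSL_2(\mathbb F_{11})$\\
\hline
Moduli & 6 & 4 & 3 & 2 & 2 & 1 & 0\\
\hline
Property $(*)$ & no & ? & yes & yes & yes & yes & yes\\
\hline
\end{tabular}
\end{center}

\subsection{A conjecture.}

By the intersection formula of \cite{R2}, two of the genus $2$ curves attached to $G$ meet exactly when $G$ contains $\mathbb D_3$ or $\mathbb D_5$. We conjecture that a very general cubic of type $G$ satisfies $(*)$ only in that case. The one case left open is $\mathbb D_2$, where the three curves are disjoint. Our proof does not cover it, because Lemma \ref{symbol} uses all six directions of deformation and this family has only four.

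\begin{thebibliography}{99}

\bibitem{ACT} D. Allcock, J. Carlson, D. Toledo, \emph{The complex hyperbolic geometry of the moduli space of cubic surfaces}, J. Algebraic Geom. 11 (2002), 659--724.

\bibitem{BG} T. Beckmann, O. de Gaay Fortman, \emph{Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties}, Compos. Math. 159 (2023), 1188--1213.

\bibitem{CarlsonGriffiths} J. Carlson, P. Griffiths, \emph{Infinitesimal variations of Hodge structure and the global Torelli problem}, Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980, 51--76.

\bibitem{CMZ} S. Casalaina-Martin, L. Marquand, Z. Zhang, \emph{The moduli space of cubic threefolds with a non-Eckardt type involution via intermediate Jacobians}, arXiv:2210.14397.

\bibitem{CZ} S. Casalaina-Martin, Z. Zhang, \emph{The moduli space of cubic surface pairs via the intermediate Jacobians of Eckardt cubic threefolds}, arXiv:2002.09861.

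\bibitem{CS} J. Cheeger, J. Simons, \emph{Differential characters and geometric invariants}, Lecture Notes in Math. 1167, Springer, 1985, 50--80.

\bibitem{CG} H. Clemens, P. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972), 281--356.

\bibitem{CTP} J.-L. Colliot-Th\'el\`ene, A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 371--397.

\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem{EGS} P. Engel, O. de Gaay Fortman, S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem{Fay} J. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem{Gabrielov} A. Gabrielov, \emph{Intersection matrices for certain singularities}, Funct. Anal. Appl. 7 (1973), 182--193.

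\bibitem{Green} M. Green, \emph{Griffiths' infinitesimal invariant and the Abel--Jacobi map}, J. Differential Geom. 29 (1989), 545--555.

\bibitem{Harris} B. Harris, \emph{Harmonic volumes}, Acta Math. 150 (1983), 91--123.

\bibitem{KK} R. Keast, M. Kerr, \emph{Normal functions over locally symmetric varieties}, arXiv:1503.08355.

\bibitem{R1} X. Roulleau, \emph{Elliptic curve configurations on Fano surfaces}, Manuscripta Math. 129 (2009), 381--399.

\bibitem{R2} X. Roulleau, \emph{Genus $2$ curve configurations on Fano surfaces}, arXiv:1002.4467.

\bibitem{Saito} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990), 221--333.

\bibitem{SaitoNF} M. Saito, \emph{Admissible normal functions}, J. Algebraic Geom. 5 (1996), 235--276.

\bibitem{TZ} Y. Tschinkel, Z. Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

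\bibitem{VoisinBook} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem{Voisin} C. Voisin, \emph{On the universal $\mathrm{CH}_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. 19 (2017), 1619--1653.

\end{thebibliography}
\end{document}
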